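\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\hgt}{\mathrm{ht}}

\title{Quantum symmetries of nearly classical geometries}
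\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}\noindent
We determine the compact quantum groups that are close to being commutative.
For every $N$ there is an $\varepsilon>0$ with the following property: if the entries of an $N\times N$ unitary corepresentation commute up to $\varepsilon$, they generate a quantum subgroup of a Drinfeld--Jimbo deformation of a compact Lie group, twisted along a maximal torus.
We deduce a stable form of the quantum rigidity of manifolds. The quantum isometries of a noncommutative space close enough to a compact connected Riemannian manifold are contained in such a deformation of a group of isometries of that manifold.
\end{abstract}

\bigskip

\section{Introduction}

Noncommutative geometry suggests that space-time and its symmetries are classical only up to small corrections. In the spectral description of the Standard Model \cite{Con94,CM08}, the correction consists in multiplying a manifold $M$ by a finite noncommutative space $F$. In other models $M$ itself is replaced by a fuzzy or deformed space which resembles it at low energy. In both cases symmetries are naturally described by compact quantum groups, and one would like to know which of them can occur.

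The two extreme situations have been studied in detail. Building on Wang's quantum automorphism groups \cite{Wan98} and on the quantum isometry groups of \cite{Gos09,BG09}, Bhowmick, D'Andrea and D{\k a}browski \cite{BDD11} showed that the quantum isometry group of $F$ is the free product $C(U(1))*A_{\mathrm{aut}}(M_3(\C))$, which is very far from a Lie group. A compact connected manifold, by contrast, has no genuine smooth quantum symmetries \cite{GJ18,Gos20}. This rigidity theorem says nothing about spaces that are merely close to a manifold, and some of those do have quantum symmetries. Two mechanisms producing them are known: the $q$-deformation of Drinfeld and Jimbo \cite{Dri86}, and twisting along a torus \cite{Res90,Rie93}. Is there a third one?

In this article we prove that there is not. Let $u$ be an $N\times N$ unitary corepresentation generating a compact quantum group $Q$. We show that if the commutators among the $u_{ij}$ and $u_{ij}^*$ are smaller than a constant depending only on $N$, in the $L^2$-norm of the Haar state, then $Q$ is a quantum subgroup of a twisted $q$-deformation $G_q^\sigma$ of a compact Lie group $G\subset U(N)$. Thus one inequality on moments of order four forces coamenability and polynomial growth. If $Q$ is of Kac type, as it is for the real finite geometries of \cite{BDD11}, then in a suitable basis the coordinates commute exactly up to phases. Combining this with \cite{Gos20}, we obtain the same conclusion for the quantum isometries of any sufficiently good noncommutative approximation of a connected manifold.

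The formal counterpart of our result is well known. Drinfeld \cite{Dri90} studied the formal deformations of the category of representations of a Lie algebra, Etingof and Kazhdan \cite{EK96} quantized Lie bialgebras, and the Poisson--Lie structures on compact groups and their quantizations are described in \cite{LS91}. These works concern families depending on a parameter, and do not apply to an individual quantum group. The closest results on individual quantum groups assume that \emph{all} the fusion rules are those of a given Lie group: see Kazhdan and Wenzl \cite{KW93} for type $A$, Tuba and Wenzl \cite{TW05} for braided categories of types $B$, $C$, $D$, and Neshveyev and Yamashita \cite{NY16} for non-Kac quantum groups of $SU(n)$ type. We assume neither fusion rules nor a braiding, and $G$ is arbitrary, possibly disconnected. On the side of rigidity, Etingof and Walton \cite{EW17} treated actions of a fixed finite-dimensional Hopf algebra on formal quantizations. Our proof uses Drinfeld's cohomological argument and a theorem of \cite{NY16}. We pass from formal to actual deformations by curve selection and Artin approximation, which are standard tools of deformation theory. The constant we obtain is not effective.

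The article is organized as follows. Sec.~\ref{sec:2} collects background on compact quantum groups and defines $G_q^\sigma$. In Sec.~\ref{sec:3} we state the main result and derive the theorem on almost commuting coordinates. Sec.~\ref{sec:4} is about quantum isometries. In Sec.~\ref{sec:5} we describe the involutive unitary $R$-matrices near the identity. The last section contains the proof of the main result, Theorem~\ref{thm:main}.

Throughout, CQG stands for compact quantum group and $h$ is the Haar state. We identify CQGs with the same dense Hopf $*$-algebra. The letter $V$ denotes a finite-dimensional Hilbert space, $V^a$ its $a$-th tensor power and $\Sigma$ the flip on $V^2$. The dual of a compact abelian group $A$ is $\hat A$.

\section{Compact quantum groups and their deformations}\label{sec:2}

\subsection{Some generalities on categories of intertwiners}

We refer to \cite{NT13} for the general theory. By a \emph{quantum group on $V$} we mean a pair $(Q,v)$, where $v$ is a unitary corepresentation of the CQG $Q$ on $V$ which generates $Q$ and is equivalent to its conjugate. We write $\CC_Q(a,b)$ for the space of intertwiners from $v^{\otimes a}$ to $v^{\otimes b}$.

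\begin{df}
A \emph{concrete category} on $V$ is a family of subspaces $\CC(a,b)\subset\Hom(V^a,V^b)$, $a,b\geq0$, which contains the identities, is closed under composition, tensor products and adjoints, and has a nondegenerate tensor in $\CC(0,2)$.
\end{df}

By Woronowicz's duality \cite{Wor88}, $(Q,v)\mapsto\CC_Q$ is a bijection between quantum groups on $V$ and concrete categories on $V$. Moreover $Q'$ is a quantum subgroup of $Q$ if and only if $\CC_Q\subset\CC_{Q'}$, and $Q$ is commutative if and only if $\Sigma\in\CC_Q(2,2)$. In the latter case $Q=C(G)$ for a closed subgroup $G\subset U(V)$, and we write $\CC_G$.

\begin{df}
A \emph{fibre functor} on $\CC$ is a family of linear maps $F:\CC(a,b)\to\Hom(V^a,V^b)$ preserving identities, composition, tensor products and adjoints. Two fibre functors are \emph{equivalent} if they are conjugate under the tensor powers of a unitary of $V$. A \emph{symmetry} of $F$ is a unitary $g$ of $V$ with $g^{\otimes b}F(X)=F(X)g^{\otimes a}$ for all $X\in\CC(a,b)$ and all $a,b$.
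\end{df}

A fibre functor is injective, since it preserves the faithful categorical trace, and its image is a concrete category.

Let $A$ be a closed abelian group of symmetries of $F$, and $\sigma$ a bicharacter of $\hat A$. Let $\Omega_a$ act on a tensor product of vectors of weights $\chi_1,\dots,\chi_a$ by the scalar $\prod_{k<l}\sigma(\chi_k,\chi_l)$. Since the operators $F(X)$ preserve the total weight,
\[
F^\sigma(X):=\Omega_bF(X)\Omega_a^*\;,\qquad X\in\CC(a,b)\;,
\]
is again a fibre functor, the \emph{twist} of $F$ by $\sigma$.

We shall use the following two results.

\begin{thm}\label{thm:known}
\begin{itemize}
\item[i)] \emph{\cite{DR89}} If $K\subset U(V)$ is a compact group, any fibre functor on $\CC_K$ with $F(\Sigma)=\Sigma$ is equivalent to the inclusion.
\item[ii)] \emph{\cite{NY16}} If $Q$ is coamenable and $K$ is its maximal quantum subgroup of Kac type, any fibre functor on $\CC_Q$ extends to $\CC_K$.
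\end{itemize}
\end{thm}

In \cite{NY16} the functor is required to preserve the dimension of every corepresentation $W$. Here this is automatic. Indeed $\dim F(W)$ is at least the norm of the fusion matrix of $W$, which is $\dim W$ by coamenability, and equality holds for all $W=V^a$.

If $W$ is an irreducible self-conjugate corepresentation and $\xi\in W\otimes W$ is an invariant unit vector, then
\begin{equation}\label{eq:c}
(\xi^*\otimes1)(1\otimes\xi)=c(W)\cdot1\;,
\end{equation}
where $|c(W)|^{-1}$ is the quantum dimension of $W$.

\subsection{Deformations of a compact Lie group}\label{sec:Gq}

Let $G$ be a compact Lie group with identity component $G^0$. Write its complexified Lie algebra as $\g=\z\oplus\g_1\oplus\dots\oplus\g_\ell$, where $\z$ is the centre and each $\g_j$ is the sum of the simple ideals in one $G$-orbit. Each $\g_j$ is an irreducible representation of $G$. Fix a maximal torus $T$ and simple roots, with root vectors $e_i$. Let $P\subset G$ be the subgroup normalizing $T$ and the set of simple roots. Then $G=G^0P$, $G^0\cap P=T$, and $\Ad(p)e_i=\chi_i(p)e_{p\cdot i}$ for some phases $\chi_i(p)$.

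Let $q=(q_1,\dots,q_\ell)\in(0,1]^\ell$. A \emph{representation of $G_q$} is a finite-dimensional unitary representation of $P$, together with commuting $*$-representations of the algebras $U_{q_j}(\g_j)$. We require that their weights are given by the action of $T$, and that their generators satisfy $pE_ip^{-1}=\chi_i(p)E_{p\cdot i}$. With the usual coproduct, these representations define a CQG $G_q$, which for $q=1$ is $G$. We recall three consequences of the standard theory \cite{NT13}.

\begin{itemize}
\item[(D1)] A representation of $G_q$ is determined by the action of $P$ on its highest weight vectors, which is an arbitrary unitary representation with dominant weights. Hence every representation $V$ of $G$ deforms to $G_q$. Near $q=1$ this can be done on the same Hilbert space, with the same action of $P$, and with generators depending analytically on $q$. Fusion rules and dimensions do not depend on $q$. In particular $G_q$ is coamenable \cite{Ban99}.
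\item[(D2)] There is an intertwiner $\Sigma R_q$ of $V\otimes V$, analytic in $q$, with $R_1=1$. One has $R_q=D_q+\sum_{\beta}\Theta_\beta$. Here $D_q$ acts by a positive scalar on each product of weight spaces and commutes with $\Sigma$. The operator $\Theta_\beta$ shifts the two weights by $(\beta,-\beta)$, where $\beta$ is a nonempty sum of positive roots of those $\g_j$ with $q_j<1$.
\item[(D3)] The square of the antipode is implemented by the positive operator $\rho_q$ acting on weight $\mu$ by $\prod_jq_j^{-2(\varrho_j,\mu)}$, where $\varrho_j$ is half the sum of the positive roots of $\g_j$. The quantum dimension is the trace of $\rho_q$. Thus $c(\g_j)$ depends only on $q_j$, and
\[
c(\g_j)^{-1}=\dim\g_j+\gamma_j(\log q_j)^2+O\big((\log q_j)^4\big)\;,\qquad\gamma_j>0\;.
\]
It equals $\dim\g_j$ only for $q_j=1$.
\end{itemize}

\begin{df}
Let $V$ be a faithful self-conjugate representation of $G$ and $\sigma$ a bicharacter of $\hat T$. We denote by $G_q^\sigma$ the quantum group on $V$ whose category is the image of $\CC_{G_q}$ under the twist of the inclusion by $\sigma$.
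\end{df}

For connected $G$ these are the multiparameter deformations of \cite{Res90,LS91}. For $q=1$ they are the deformations of Rieffel \cite{Rie93}. In that case, in a basis of vectors of weights $\mu_i$, the image of $\Sigma$ gives the relations
\begin{equation}\label{eq:phases}
v_{ij}v_{kl}=\omega_{ik}\,\overline{\omega_{jl}}\;v_{kl}v_{ij}\;,\qquad
\omega_{ik}:=\sigma(\mu_i,\mu_k)\,\overline{\sigma(\mu_k,\mu_i)}\;.
\end{equation}

\section{Quantum groups close to a compact Lie group}\label{sec:3}

\subsection{The main result}

\begin{df}
A sequence $(Q_n,v_n)$ of quantum groups on $V$ \emph{converges} to $(Q,v)$ if, for all $a,b$, the orthogonal projection onto $\CC_{Q_n}(a,b)$ converges to the one onto $\CC_Q(a,b)$.
\end{df}

Every sequence has a subsequence along which all these projections converge. The limit spaces are closed under the categorical operations. So they define a quantum group on $V$ as soon as they contain a nondegenerate tensor of $V^2$.

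\begin{thm}\label{thm:main}
Let $(Q_n,v_n)$ be quantum groups on $V$ converging to a compact group $G\subset U(V)$. For all large $n$ there are $q_n\in(0,1]^\ell$, with $q_n\to1$, and bicharacters $\sigma_n$ of $\hat T$ such that, after a unitary change of basis of $V$, $Q_n$ is a quantum subgroup of $G_{q_n}^{\sigma_n}$.
\end{thm}

\begin{proof}
See Sec.~\ref{sec:6}.
\end{proof}

\begin{rem}\label{rem:kac}
For fixed $a,b$ and large $n$, the spaces of intertwiners of $Q_n$ and of $G_{q_n}^{\sigma_n}$ both have dimension $\dim\CC_G(a,b)$, so they coincide. Hence $\g_j$ stays irreducible on $Q_n$, with the same constant $c(\g_j)$. By \emph{(D3)}, if $Q_n$ is of Kac type and $n$ is large, then $q_n=1$.
\end{rem}

\subsection{Almost commuting coordinates}

Let $Q$ be a CQG generated by an $N\times N$ unitary corepresentation $u$, not necessarily self-conjugate. Its \emph{defect} $\delta(u)\geq0$ is defined by
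\[
\delta(u)^2:=\sum\nolimits_{x,y}h\big([x,y]^*[x,y]\big)\;,
\]
where $x$ and $y$ run through the $2N^2$ elements $u_{ij}$ and $u_{ij}^*$. It does not depend on the orthonormal basis, and vanishes exactly when $Q$ is commutative. It is small whenever the commutators are small in norm.

\begin{thm}\label{thm:gap}
For every $N$ there is $\varepsilon_N>0$ with the following property. If $\delta(u)<\varepsilon_N$, then $Q$ is a quantum subgroup of $G_q^\sigma$ for some closed subgroup $G\subset U(N)$, some $q$ and some $\sigma$, and $u$ is the restriction of a corepresentation of $G_q^\sigma$. If $Q$ is of Kac type, one can take $q=1$.
\end{thm}

\begin{proof}
Otherwise there is a sequence of counterexamples $(Q_n,u_n)$ with $\delta(u_n)\to0$. We drop the index $n$ from matrix entries.

Choose a basis in which $u_n$ is block diagonal with irreducible blocks and the Woronowicz matrix $\rho=\mathrm{diag}(\rho_i)$ is diagonal. On a block of size $m$ and quantum dimension $d$, the orthogonality relations give
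\[
h(u_{ij}u_{ij}^*)=\rho_j/d\;,\qquad h(u_{ij}^*u_{ij})=\rho_i^{-1}/d\;.
\]
These two numbers differ by at most $\delta(u_n)$ for all $i,j$ in the block. Both $(\rho_j/d)_j$ and $(\rho_i^{-1}/d)_i$ are probability vectors, so all their entries are within $\delta(u_n)$ of $1/m$. Hence $\rho\to1$.

The corepresentation $v_n:=u_n\oplus\rho^{1/2}\,\overline{u_n}\,\rho^{-1/2}$ on $V=\C^N\oplus\C^N$ is unitary and self-conjugate. The standard invariant tensors pairing its two summands converge to $\sum_ie_i\otimes e_i$. Along a subsequence, $(Q_n,v_n)$ therefore converges to a quantum group on $V$.

Put $U=v_n^{\otimes2}$. The operator $\Sigma_n:=(\id\otimes h)\big(U^*(\Sigma\otimes1)U\big)$ belongs to $\CC_{Q_n}(2,2)$, and
\[
\Sigma_n-\Sigma=(\id\otimes h)\big(U^*[\Sigma\otimes1,U]\big)\;.
\]
The entries of $[\Sigma\otimes1,U]$ are commutators of entries of $v_n$. By the Cauchy--Schwarz inequality, $\Sigma_n\to\Sigma$. So the limit is a compact group $G$. It preserves the two summands of $V$ and acts on them by conjugate representations, hence $G\subset U(N)$.

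Now apply Theorem~\ref{thm:main}. By Remark~\ref{rem:kac}, for large $n$ the projection onto $u_n$ is an intertwiner of $G_{q_n}^{\sigma_n}$, and $q_n=1$ in the Kac case. This is a contradiction.
\end{proof}

The Haar moments of $G_q^\sigma$ are continuous in $(q,\sigma)$, so its defect tends to $0$ as $q$ and $\sigma$ tend to $1$. Thus both kinds of deformation do occur in Theorem~\ref{thm:gap}.

\begin{cor}\label{cor:gap}
Suppose that $\delta(u)<\varepsilon_N$.
\begin{itemize}
\item[i)] The products of at most $k$ entries of $u$ and $\bar u$ span a space of dimension $O(k^{N^2})$, and $Q$ is coamenable.
\item[ii)] If $Q$ is of Kac type, there are an orthonormal basis and phases $\omega_{ik}=\overline{\omega_{ki}}$ such that
\[
u_{ij}u_{kl}=\omega_{ik}\overline{\omega_{jl}}\;u_{kl}u_{ij}\;,\qquad
u_{ij}u_{kl}^*=\overline{\omega_{ik}}\omega_{jl}\;u_{kl}^*u_{ij}\;.
\]
\end{itemize}
\end{cor}

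\begin{proof}
By (D1), the dimension in i) is at most the corresponding one for $G$, and $\dim G\leq N^2$. Polynomial growth implies coamenability \cite{BV09}. Part ii) follows from \eqref{eq:phases}.
\end{proof}

\begin{rem}
If $Q$ coacts on a finite spectral triple by real structure preserving isometries in the sense of \cite{BDD11}, then the conjugate matrix of its corepresentation on the Hilbert space is unitary. So the quantum group generated by that corepresentation is of Kac type. By Corollary~\ref{cor:gap}, either its coordinates commute up to phases, or its defect is at least a constant depending only on the dimension of the Hilbert space.
\end{rem}

\section{Quantum isometries of spaces close to a manifold}\label{sec:4}

\subsection{Stability of quantum rigidity}

Let $M$ be a compact connected Riemannian manifold without boundary, with Laplacian $\LL$ and volume normalized to $1$. Fix orthonormal real smooth functions $f=(f_1,\dots,f_d)$ which embed $M$ in $\R^d$. For instance, one can take the eigenfunctions of $\LL$ below a large enough energy.

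Consider data $(A_n,\varphi_n,\LL_n,a^{(n)})$, where $A_n$ is a unital $*$-algebra generated by a self-adjoint $d$-tuple $a^{(n)}$, $\varphi_n$ is a state, and $\LL_n:A_n\to A_n$ is linear.

\begin{df}
These data \emph{converge to $M$} if, for all noncommutative polynomials $p,p'$,
\[
\varphi_n\big(p(a^{(n)})\big)\to\int_Mp(f)\;,\qquad
\varphi_n\big(p(a^{(n)})\,\LL_np'(a^{(n)})\big)\to\int_Mp(f)\,\LL p'(f)\;.
\]
A CQG \emph{coacts isometrically} on $A_n$ if it has a faithful coaction which preserves $\varphi_n$, commutes with $\LL_n$ and leaves the span of $a^{(n)}$ invariant.
\end{df}

The last condition is automatic when this span is a sum of eigenspaces of $\LL_n$.

\begin{thm}\label{thm:stab}
Suppose that the data converge to $M$, and let $Q_n$ coact isometrically on $A_n$. For every large $n$ there is a closed group $G$ of isometries of $M$ such that $Q_n$ is a quantum subgroup of some $G_q^\sigma$. If the states $\varphi_n$ are traces, one can take $q=1$.
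\end{thm}

\begin{proof}
The Gram matrix of $a^{(n)}$ tends to $1$. After a change of basis tending to the identity, the coaction on the span of $a^{(n)}$ is thus a unitary corepresentation $v_n$ on $V=\C^d$, which generates $Q_n$. The multilinear forms
\[
\varphi_n(a_{i_1}\cdots a_{i_k})\;,\qquad
\varphi_n\big(a_{i_1}\cdots a_{i_k}\,\LL_n(a_{j_1}\cdots a_{j_l})\big)
\]
are intertwiners. In particular $\varphi_n(a_ia_j)$ is a nondegenerate invariant form, so $v_n$ is self-conjugate. If $\varphi_n$ is a trace, this form is real and symmetric, and $Q_n$ is of Kac type.

Every subsequence has a further subsequence converging to a quantum group $(Q,v)$ on $V$, for which the corresponding integrals over $M$ are intertwiners. By Theorem~\ref{thm:main} and Remark~\ref{rem:kac}, it suffices to show that $Q$ is a group of isometries of $M$. We take $Q$ in reduced form.

Since $\int_Mf_if_j=\delta_{ij}$, the entries of $v$ are self-adjoint. Let $\mathcal{A}$ be the algebra generated by $f$. The kernel of the map from the tensor algebra of $V$ onto $\mathcal{A}$ is the radical of the invariant form $\int_Mp(f)p'(f)$, hence a subcomodule. So $\alpha(f_j)=\sum_if_i\otimes v_{ij}$ defines a coaction on $\mathcal{A}$. We have $(\int_M\otimes\, h)\alpha=\int_M$, and both states are faithful. Therefore $\alpha$ is isometric and extends to $C(M)$.

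A smooth function on $M$ has the form $\phi(f)$ with $\phi\in C_c^\infty(\R^d)$, and
\[
\alpha(\phi(f))=\int_{\R^d}\hat\phi(y)\exp\Big(i\sum\nolimits_jy_j\alpha(f_j)\Big)dy\;.
\]
By Duhamel's formula, the derivatives along $M$ of the exponential grow polynomially in $y$. Hence $\alpha$ maps $C^\infty(M)$ continuously into $C^\infty(M,Q)$. The span of $\alpha(\mathcal{A})(1\otimes Q)$ contains the algebraic tensor product of $\mathcal{A}$ and $Q$, so it is dense in the Fr\'echet space $C^\infty(M,Q)$.

Goswami's theorem \cite{Gos20} states that a CQG with a faithful coaction on a compact connected manifold having these two properties is $C(G)$, for a compact group $G$ acting smoothly. Here $G$ preserves the volume and the form $\int_M\phi\,\LL\phi'$ on $\mathcal{A}$, which is dense in $C^\infty(M)$. So $G$ commutes with $\LL$, and acts by isometries.
\end{proof}

\subsection{Fuzzy projective spaces}

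As an illustration, let $A_k=\End(\mathrm{Sym}^k\C^N)$, with its normalized trace and the Laplacian $\LL_k$ given by the Casimir element of $SU(N)$. Let $Q_k$ be the largest quantum subgroup of $A_{\mathrm{aut}}(A_k)$ commuting with $\LL_k$. For $k=1$ this is all of $A_{\mathrm{aut}}(M_N(\C))$. With $N=3$ it is the colour factor found in \cite{BDD11}.

\begin{cor}
For fixed $N$ and all large $k$, $Q_k$ is commutative.
\end{cor}

\begin{proof}
The first nontrivial eigenspace $V$ of $\LL_k$ is the image of $\mathfrak{sl}_N$, and generates $A_k$. Divide the generators by $k$. Their moments then converge to those of the moment map of $\C P^{N-1}$ \cite{Sim80}. The moments involving $\LL_k$ converge as well, by equivariance.

By Theorem~\ref{thm:stab}, for large $k$ the category of $Q_k$ contains $\Sigma R$, where $R$ is diagonal in a product basis and $R(e_i\otimes e_i)=e_i\otimes e_i$. Since $PU(N)$ is a subgroup of $Q_k$, it normalizes the commutative $*$-algebra generated by the slices $(\phi\otimes\id)(R)$. Being connected, it centralizes this algebra. But $PU(N)$ acts irreducibly on $V$, so the slices are scalar and $R=1$.
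\end{proof}

\section{Some remarks on unitary $R$-matrices}\label{sec:5}

\begin{prop}\label{prop:R}
There is $\eta\in(0,1)$, depending only on $\dim V$, with the following property. If $R$ is a unitary on $V^2$ with
\begin{equation}\label{eq:YB}
R_{21}R=1\;,\qquad R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}\;,
\end{equation}
and $\|R-1\|<\eta$, then there is an orthonormal basis $(e_i)$ of $V$ such that every $e_i\otimes e_j$ is an eigenvector of $R$.
\end{prop}

\begin{proof}
Suppose that $R_n\to1$ are counterexamples. We let $U(V)$ act on tensor powers of $\End(V)$ by simultaneous conjugation, and use Hilbert--Schmidt inner products.

\medskip\noindent{\bf 1.}
Let $S_n\subset U(V)$ be a torus of largest possible dimension fixing $R_n$, and diagonalize it. By maximality, it is the identity component of a group of diagonal matrices defined by equations $s_is_j=s_ks_l$. There are finitely many such groups. After conjugating and passing to a subsequence, we may assume $S_n=S$. Let $i\fs$ be its Lie algebra.

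For $\theta\in\Lambda^2\fs$, the operator $e^{i\theta}R_ne^{i\theta}$ is $S$-invariant and again satisfies \eqref{eq:YB} (this is the twist of \cite{Res90}). By the implicit function theorem there are $\theta_n\to0$ such that the logarithm of $R_n':=e^{i\theta_n}R_ne^{i\theta_n}$ is orthogonal to $\Lambda^2\fs$. We have $R_n'\neq1$, since $R_n$ is a counterexample. Write $R_n'=\exp(i\epsilon_nr_n)$, with $r_n$ Hermitian and antisymmetric, $\|r_n\|=1$ and $\epsilon_n\to0$. We may assume $r_n\to r$.

\medskip\noindent{\bf 2.}
Let $Y(x)$ be the difference of the two sides of the Yang--Baxter equation for $R=e^{ix}$. The map $Y$ is analytic and equivariant. On antisymmetric tensors its leading term is a nonzero multiple of the Schouten bracket $[x,x]$. Hence $[r,r]=0$.

Let $\fa$ be the smallest real space of Hermitian matrices with $r\in\Lambda^2\fa$. The equation $[r,r]=0$ says that $i\fa$ is a Lie subalgebra of $\mathfrak{u}(V)$ on which $r^{-1}$ is a nondegenerate $2$-cocycle. Such an algebra is abelian \cite{Chu74}. Indeed, the cocycle makes the centre orthogonal to the semisimple part, and on a nonzero semisimple algebra every $2$-cocycle is a coboundary, hence degenerate.

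The connected group $S$ fixes $r$, so it normalizes $\fa$ and therefore centralizes it. Since $r$ is nonzero and orthogonal to $\Lambda^2\fs$, we have $\fa\not\subset\fs$. So $S$ and $\exp(i\fa)$ generate a torus strictly larger than $S$.

\medskip\noindent{\bf 3.}
Conjugate $R_n$ by an element of the centralizer of $S$, chosen so as to minimize $\|r_n-r\|$. Then still $r_n\to r$, and $r_n$ is orthogonal to $\ad(X)r$ for every $X\in\End(V)$ commuting with $S$.

Let $\Pi$ be the orthogonal projection onto the $\fa$-invariant tensors, and write
\[
r_n=\Pi r_n+\delta_nw_n\;,\qquad\delta_n=\|r_n-\Pi r_n\|\to0\;.
\]
If $\delta_n=0$, then $R_n$ is fixed by the larger torus, which is impossible. So $\|w_n\|=1$, and we may assume $w_n\to w$. The tensor $w$ is antisymmetric and $S$-invariant, and $\Pi w=0$. It is orthogonal to all the tensors $\ad(X)r$ above, because $\Pi(\ad(X)r)=\ad(\Pi X)r=0$.

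By equivariance $(1-\Pi)Y(\epsilon_n\Pi r_n)=0$, while $Y(\epsilon_nr_n)=0$. Subtract, divide by $\epsilon_n^2\delta_n$ and pass to the limit. This gives $[r,w]=0$.

Decompose $w=\sum_{\mu\neq0}w_\mu$ into weight vectors for $\fa$, and put $r(\mu)=(\mu\otimes\id)(r)\in\fa$. This vector is nonzero because $r$ is nondegenerate on $\fa$. Since $\fa$ is abelian, $[r,w_\mu]$ is a nonzero multiple of $r(\mu)\wedge w_\mu$. Hence $w_\mu=r(\mu)\wedge X_\mu$ for some $X_\mu\in\End(V)$, which by averaging can be taken $S$-invariant and of weight $\mu$. But then $r(\mu)\wedge X_\mu$ is proportional to $\ad(X_\mu)r$. So $w$ is orthogonal to itself, contradicting $\|w\|=1$.
\end{proof}

\begin{cor}\label{cor:R}
Let $K\subset U(V)$ be a compact group with maximal torus $T$, and suppose $V$ is self-conjugate. Let $0<\delta\leq\eta$ be such that $\log k$ lies in the Lie algebra of $K$ whenever $k\in K$ and $\|k-1\|<\delta$. Then any fibre functor $F$ on $\CC_K$ with $\|F(\Sigma)-\Sigma\|<\delta$ is equivalent to the twist of the inclusion by a bicharacter of $\hat T$.
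\end{cor}

\begin{proof}
Write $F(\Sigma)=\Sigma R$. Then $R$ satisfies \eqref{eq:YB}, so $R(e_i\otimes e_j)=\lambda_{ij}\,e_i\otimes e_j$ in some orthonormal basis. We have $\lambda_{ij}\lambda_{ji}=1$ and $|\lambda_{ij}-1|<\delta$, hence $\lambda_{ii}=1$.

For $X\in\CC_K(a,b)$, apply $F$ to the identity which moves one strand across $X$ by flips. It shows that each $l_i:=\mathrm{diag}(\lambda_{i1},\lambda_{i2},\dots)$ is a symmetry of $F$. Let $A$ be the closed group generated by the $l_i$, and $\chi_j\in\hat A$ the weight of $e_j$. The $\chi_j$ generate $\hat A$, and $\lambda_{ij}=\chi_j(l_i)=\overline{\chi_i(l_j)}$. So $(\chi_i,\chi_j)\mapsto\lambda_{ij}$ extends to an alternating bicharacter of $\hat A$. Decomposing $\hat A$ into cyclic groups, we find a bicharacter $\sigma$ with $\sigma(\chi_i,\chi_j)\overline{\sigma(\chi_j,\chi_i)}=\lambda_{ij}$.

Then $F^\sigma(\Sigma)=\Sigma$. By Theorem~\ref{thm:known}~i), after a unitary conjugation $F^\sigma$ is the inclusion. Since $A$ consists of symmetries of $F^\sigma$, we now have $A\subset K$. The logarithms of the $l_i$ commute and lie in the Lie algebra of $K$. After a further conjugation by an element of $K$ we get $A\subset T$. Thus $F$ is the twist of the inclusion by the pull-back of $\sigma^{-1}$ to $\hat T$.
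\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:6}

We fix $G\subset U(V)$ and put $\CC=\CC_G$. We first show that the categories of the $G_q$ are generated in bounded degree. Then we classify the formal deformations of $\CC$, and transfer the result to the concrete categories near $\CC$. The last step identifies the resulting fibre functors by means of Sec.~\ref{sec:5}.

It is convenient to write $q_j=e^{-s_j^2}$, where $s$ ranges over a small closed cube $I\subset\R^\ell$ centred at $0$. Let $\CC_s$ be the category of $G_q$. By (D1), the spaces $\CC_s(a,b)$ have constant dimension, so the orthogonal projections onto them are analytic in $s$. Let $\OO$ be the ring of complex-valued functions that are real analytic in a neighbourhood of $I$. It is noetherian by Frisch's theorem \cite{Fri67}.

\begin{lemma}\label{lemma:gen}
There is $r\geq2$ such that, for every $s\in I$, the category $\CC_s$ is generated by the spaces $\CC_s(a,b)$ with $a,b\leq r$.
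\end{lemma}

\begin{proof}
Let $B$ be the $\OO$-algebra with generators $u_{ij}$, indexed by a basis of weight vectors of $V$, and relations $R_qu_{13}u_{23}=u_{23}u_{13}R_q$. We show that $B$ is noetherian by the usual filtration argument (cf.~\cite[Ch.~I.8]{BrG02}).

Let $\hgt(i)$ be the pairing of the $i$-th weight with the sum of the positive coroots, and put $\nu(u_{ij})=\hgt(i)-\hgt(j)$. By (D2), each relation says that $u_{ij}u_{kl}$ equals a unit of $\OO$ times $u_{kl}u_{ij}$, plus further quadratic monomials. In each of these monomials the two factors have $\nu$-values $\nu(u_{ij})-m$ and $\nu(u_{kl})+m$, for some $m>0$. Filter $B$ by giving $u_{ij}$ the degree $m_0-\nu(u_{ij})^2$, with $m_0$ large enough for all degrees to be positive. If $\nu(u_{ij})\leq\nu(u_{kl})$, the further monomials have degree smaller than that of $u_{ij}u_{kl}$. So any two generators commute up to a unit in the associated graded algebra. That algebra is a quotient of an iterated skew polynomial ring over $\OO$, and hence $B$ is noetherian.

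Consider the ideal of $B$ generated by the entries of all the matrices $X(s)u^{\otimes a}-u^{\otimes b}X(s)$, where $X(s)$ is an analytic section of $\CC_s(a,b)$. It is generated by those with $a,b\leq r$, for some $r\geq2$.

Now fix $s$, and take the quantum group of the category generated by the $\CC_s(a,b)$ with $a,b\leq r$. Its fundamental matrix satisfies the defining relations of $B$ and the relations with $a,b\leq r$, evaluated at $s$. Hence it satisfies all of them, and its category is $\CC_s$.
\end{proof}

A \emph{formal deformation} of $\CC$ is a family of $\C[[t]]$-submodules $\DD(a,b)\subset\Hom(V^a,V^b)[[t]]$ which are direct summands and reduce to $\CC(a,b)$ modulo $t$. We require that it contains the identities and is closed under composition, tensor products and adjoints, with $t^*=t$. An \emph{isomorphism} of formal deformations is a family of $\C[[t]]$-linear bijections which preserves these operations and is the identity modulo $t$.

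Let $\UU^n$ be the linear dual of the algebra of representative functions on $G^n$. It is the product of the algebras $\End(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n})$, over all $n$-tuples of irreducible representations of $G$. We call an element \emph{invariant} if it commutes with the diagonal copy of $G$.

Let $\DD$ be a formal deformation. Projections and partial isometries lift from $\CC$ to $\DD$. So each $V_\lambda$ lifts to a simple subobject of some $V^a[[t]]$, which we identify unitarily with $V_\lambda[[t]]$, and every object is a direct sum of these. Thus $\UU^1[[t]]$ acts on every object, and the morphisms of $\DD$ are the module maps.

Lift the isometries $w:V_\nu\to V_\lambda\otimes V_\mu$ of an orthogonal decomposition to isometries $w_t$ decomposing the tensor product in $\DD$. Put $J=\sum w_tw^*$ on $V_\lambda\otimes V_\mu$, with $J=1$ if one factor is trivial. Then $J\in\UU^2[[t]]$ is unitary, $J\equiv1\bmod t$, and $x\in\UU^1$ acts on tensor products by $J\Delta(x)J^*$. This coproduct is coassociative, so
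\[
\Phi_J:=(\id\otimes\Delta)(J^*)\,(1\otimes J^*)\,(J\otimes1)\,(\Delta\otimes\id)(J)
\]
is invariant. It satisfies the pentagon equation, and $\DD$ is unitarily equivalent to $(\Rep\,G)[[t]]$ with associator $\Phi_J$. This equivalence class does not change under the substitutions
\begin{equation}\label{eq:gauge}
J\mapsto(y\otimes y)\,J\,\Delta(y)^*\,E\;,
\end{equation}
where $y$ and $E$ are unitaries congruent to $1$ modulo $t$, and $E$ is invariant. We always take them normalized, that is, equal to $1$ when one of the representations is trivial.

Let $c_j(\DD)$ be the constant \eqref{eq:c} for the lift of $\g_j$. If $\xi\in\g_j\otimes\g_j$ is the $G$-invariant unit vector, then
\begin{equation}\label{eq:cPhi}
c_j(\DD)\cdot1=(\xi^*\otimes1)\,\Phi_J^*\,(1\otimes\xi)\;.
\end{equation}

The next lemma adapts the uniqueness argument of \cite{Dri90} to groups that may be disconnected or have a centre.

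\begin{lemma}\label{lemma:unique}
If $c_j(\DD)=c_j(\DD')$ for all $j$, then $\DD$ and $\DD'$ are isomorphic.
\end{lemma}

\begin{proof}
The spaces $\UU^n$ form the Hochschild complex, with differential $d$, of the algebra of representative functions on $G$ with coefficients in the counit. We use normalized cochains. Since $G$ is smooth at the identity, the cohomology is $\Lambda^n\g$. The same holds for the subcomplex $\UU_0^n$ associated with $G^0$, so the quotient $\UU/\UU_0$ is acyclic.

Averaging over conjugation by $G$ commutes with $d$. Hence the third cohomology of the invariant part of $\UU_0$ is
\[
(\Lambda^3\g)^G=\C\,\kappa_1\oplus\dots\oplus\C\,\kappa_\ell\oplus(\Lambda^3\z)^G\;,
\]
where $\kappa_j$ is the tensor of structure constants of $\g_j$ in an orthonormal basis of its compact form. The differential commutes with $*$. So all the corrections below can be chosen skew-adjoint, and their exponentials are unitary.

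\medskip\noindent{\bf 1.}
We claim that one may assume $J\in\UU_0^2[[t]]$. Suppose that $J\equiv J_0(1+t^mx)\bmod t^{m+1}$, with $J_0\in\UU_0^2[[t]]$ unitary. Then $\Phi_J\equiv\Phi_{J_0}-t^mdx$. Since $\Phi_J$ is invariant, $dx$ is invariant modulo $\UU_0$. If $x^G$ is the average of $x$, then $x-x^G$ is therefore a cocycle in $\UU/\UU_0$. So $x\in x^G+d\,\UU^1+\UU_0^2$. A substitution \eqref{eq:gauge} of order $t^m$ removes the first two terms. The claim follows by induction on $m$.

\medskip\noindent{\bf 2.}
Let $J,J'\in\UU_0^2[[t]]$ correspond to $\DD$ and $\DD'$, and suppose that $\Phi_{J'}\equiv\Phi_J+t^m\psi\bmod t^{m+1}$. By the pentagon equation, $\psi$ is an invariant $3$-cocycle in $\UU_0$. We show that its class vanishes.

By \eqref{eq:cPhi} and the hypothesis, $(\xi^*\otimes1)\psi(1\otimes\xi)=0$ on each $\g_j$. This expression vanishes on coboundaries of normalized invariant cochains. It vanishes on $\Lambda^3\z$ and on $\kappa_i$ for $i\neq j$, which act trivially on $\g_j$. On $\kappa_j$ it is a nonzero multiple of the Casimir operator of $\g_j$. So the class of $\psi$ lies in $\Lambda^3\z$.

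Let $\pi$ be the push-forward along the map from $G^0$ to the torus $G^0/[G^0,G^0]$. It is a morphism of complexes and of algebras, with commutative target. Hence
\[
\log\pi(\Phi_{J'})-\log\pi(\Phi_J)=-d\big(\log\pi(J')-\log\pi(J)\big)\;,
\]
and $\pi(\psi)$ is a coboundary. In cohomology $\pi$ is injective on $\Lambda^3\z$. So the class of $\psi$ is zero.

Thus $\psi=dx$ with $x\in\UU_0^2$ invariant. Replacing $J'$ by $J'\exp(t^mx)$ makes the associators agree modulo $t^{m+1}$. By induction we reach $\Phi_{J'}=\Phi_J$. The resulting unitary tensor equivalence is the identity modulo $t$ and sends $V$ to $V$. Its restriction to the tensor powers of $V$ is the required isomorphism.
\end{proof}

\begin{lemma}\label{lemma:formal}
After the substitution $t\mapsto t^4$, every formal deformation of $\CC$ is isomorphic to $\CC_{s(t)}$ for some $s(t)\in t\,\R[[t]]^\ell$.
\end{lemma}

\begin{proof}
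Write the invariant unit vector of the lift of $\g_j$ as $\sum_{k,l}\xi_{kl}\,e_k\otimes e_l$. Taking the trace in \eqref{eq:c} gives
\[
1-c_j(\DD)\dim\g_j=\tfrac12\sum\nolimits_{k,l}|\xi_{kl}-\xi_{lk}|^2\;.
\]
So this series is real and has no constant term, and it is either zero or has positive leading coefficient. After the substitution it is the fourth power of a real series. By (D3), the same quantity for $\CC_s$ is the fourth power of a real series in $s_j$ with a simple zero at $0$. We can therefore solve $c_j(\CC_{s(t)})=c_j(\DD)$ for each $s_j(t)$, and apply Lemma~\ref{lemma:unique}.
\end{proof}

We now return to actual categories. Let $r$ be as in Lemma~\ref{lemma:gen}. Choose a basis $(b_k)$ of $\bigoplus_{a,b\leq r}\Hom(V^a,V^b)$, with each $b_k$ lying in a single summand, which we call its \emph{type}. Let $\mathcal{E}$ be the real vector space of tuples $x=(x_k)$ in which $x_k$ has the same type as $b_k$. Let $\mathbf{x}(s)\in\mathcal{E}$ consist of the orthogonal projections of the $b_k$ onto $\CC_s$. It is analytic in $s$ and generates $\CC_s$.

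A \emph{word} $w$ is an expression built from symbols $x_k$, $x_k^*$ and identities by composition and tensor product. The operator $w(x)$ depends polynomially on $x\in\mathcal{E}$. Let $\langle x\rangle(a,b)$ be the span of the operators $w(x):V^a\to V^b$, and put
\[
\mathcal{X}:=\big\{x\in\mathcal{E}:\ \dim\langle x\rangle(a,b)\leq\dim\CC(a,b)\ \text{ for all }a,b\big\}\;.
\]
This set is defined by the vanishing of minors, so it is real algebraic. By Hilbert's basis theorem, \emph{finitely many pairs $(a,b)$ suffice to define it}.

\begin{lemma}\label{lemma:actual}
For every $\delta>0$, each $x\in\mathcal{X}$ close enough to $\mathbf{x}(0)$ has the following property. There are $s\in I$ with $|s|\leq\delta$ and a fibre functor $F$ on $\CC_s$, with image in $\langle x\rangle$, such that $\|F(\mathbf{x}_k(s))-\mathbf{x}_k(0)\|\leq\delta$ for all $k$.
\end{lemma}

\begin{proof}
Let $\mathcal{Y}$ be the set of $(s,y)\in I\times\mathcal{E}$ such that, for all $a,b$, the pairs $\big(w(\mathbf{x}(s)),w(y)\big)$ of operators $V^a\to V^b$ span a space of dimension at most $\dim\CC(a,b)$. By Lemma~\ref{lemma:gen}, the first components already span a space of that dimension. So $(s,y)\in\mathcal{Y}$ if and only if $\mathbf{x}_k(s)\mapsto y_k$ extends to a fibre functor on $\CC_s$. The set $\mathcal{Y}$ is defined by minors, which are polynomials in $y,\bar y$ with coefficients in $\OO$. Since $\OO$ is noetherian, finitely many of them suffice.

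Let $\gamma$ denote a complex matrix acting on tuples by linear combinations within each type. Fix a small $\delta'>0$. Let $\mathcal{Z}$ be the set of $x\in\mathcal{E}$ such that $(s,\gamma x)\in\mathcal{Y}$ for some $s$ and $\gamma$ with $|s|\leq\delta'$ and $\|\gamma-1\|\leq\delta'$. It suffices to show that $\mathcal{Z}$ contains a neighbourhood of $\mathbf{x}(0)$ in $\mathcal{X}$.

Suppose it does not. The set $\mathcal{Z}$ is a proper projection of a semianalytic set, so $\mathcal{X}\setminus\mathcal{Z}$ is subanalytic. By the curve selection lemma \cite{BM88}, there is an analytic arc $x(t)$ with $x(0)=\mathbf{x}(0)$ and $x(t)\in\mathcal{X}\setminus\mathcal{Z}$ for small $t>0$. We replace $t$ by $t^4$.

Let $\DD(a,b)$ be the $\C[[t]]$-span of the Taylor series of the words $w(x(t))$. Its reduction modulo $t$ is $\CC(a,b)$. Its rank is at most $\dim\CC(a,b)$, because the arc lies in $\mathcal{X}$. Hence it is a direct summand, and $\DD$ is a formal deformation of $\CC$.

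By Lemma~\ref{lemma:formal} there is an isomorphism $\iota:\CC_{s(t)}\to\DD$. For $a,b\leq r$, the module $\DD(a,b)$ is spanned by the $x_k(t)$ of that type, by Nakayama's lemma. Moreover $\iota(\mathbf{x}_k(s(t)))-x_k(t)$ lies in $t\DD$. So
\[
\iota\big(\mathbf{x}(s(t))\big)=\gamma(t)\,x(t)
\]
for a formal matrix $\gamma(t)$ with $\gamma(0)=1$. Thus $(s(t),\gamma(t))$ is a formal solution of the finite system of analytic equations expressing $(s,\gamma\,x(t))\in\mathcal{Y}$.

By Artin's approximation theorem \cite{Art68}, this system has a convergent solution with the same constant term. Then $x(t)\in\mathcal{Z}$ for all small $t$, a contradiction.
\end{proof}

Let $K_s\subset U(V)$ be the group of symmetries of the inclusion functor of $\CC_s$. It is the abelianization of $G_q$, and contains $T$.

\begin{lemma}\label{lemma:Ks}
The group $K_s$ is the maximal quantum subgroup of Kac type of $G_q$. For small $s$, the torus $T$ is maximal in $K_s$, and the groups $K_s$ fall into finitely many conjugacy classes in $U(V)$.
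\end{lemma}

\begin{proof}
Let $K$ be a quantum subgroup of Kac type. Its antipode is involutive, so $\rho_q\in\CC_K(1,1)$ by (D3). Let $p_\tau$ be the spectral projections of $\rho_q$. Each $\Theta_\beta$ in (D2) changes the eigenvalue of $\rho_q$ on the first factor. Hence
\[
\sum\nolimits_{\tau,\tau'}(p_{\tau'}\otimes p_\tau)\,\Sigma R_q\,(p_\tau\otimes p_{\tau'})=\Sigma D_q
\]
belongs to $\CC_K(2,2)$. Its square is the positive operator $D_q^2$, so $D_q$ and $\Sigma$ belong to $\CC_K(2,2)$ as well. Thus $K$ is commutative and is contained in $K_s$.

The elements of $K_s$ fix $\mathbf{x}(s)$, and the stabilizer of $\mathbf{x}(0)$ is $G$. So $K_s$ lies in any given neighbourhood of $G$ when $s$ is small. By the theorem of Montgomery and Zippin \cite{MZ42}, it is then conjugate in $U(V)$ to a subgroup of $G$. This subgroup has maximal rank, because $T\subset K_s$.

Finally, only finitely many closed subgroups of $G$ contain $T$. Each is determined by a set of roots and a subgroup of the finite group $N_G(T)/T$.
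\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]~\\[2pt]
We first construct a functor from $\CC_s$ to $\CC_{Q_n}$, and then show that it is a twist.

\medskip\noindent{\bf 1.}
Let $x^{(n)}\in\mathcal{E}$ consist of the orthogonal projections of the $b_k$ onto $\CC_{Q_n}$. Then $x^{(n)}\to\mathbf{x}(0)$ and $\langle x^{(n)}\rangle\subset\CC_{Q_n}$. For fixed $a,b$ and large $n$ we have $\dim\CC_{Q_n}(a,b)=\dim\CC(a,b)$. Since $\mathcal{X}$ is defined by finitely many pairs $(a,b)$, it follows that $x^{(n)}\in\mathcal{X}$ for large $n$.

Lemma~\ref{lemma:actual} now gives $s_n\to0$ and fibre functors
\[
F_n:\CC_{s_n}\to\CC_{Q_n}\;,\qquad F_n(\mathbf{x}_k(s_n))\to\mathbf{x}_k(0)\;.
\]
Let $q_n$ correspond to $s_n$. The intertwiner $\Sigma R_{q_n}$ is a linear combination of the $\mathbf{x}_k(s_n)$ with convergent coefficients, and it tends to $\Sigma$. Hence $F_n(\Sigma R_{q_n})\to\Sigma$.

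\medskip\noindent{\bf 2.}
By (D1), Lemma~\ref{lemma:Ks} and Theorem~\ref{thm:known}~ii), $F_n$ extends to a fibre functor $F_n'$ on the category of the compact group $K_{s_n}$. On the endomorphisms of $V^2$ it is a $*$-homomorphism of $C^*$-algebras, hence contractive. Therefore
\[
\|F_n'(\Sigma)-\Sigma\|\leq\|\Sigma-\Sigma R_{q_n}\|+\|F_n(\Sigma R_{q_n})-\Sigma\|\longrightarrow0\;.
\]
By Lemma~\ref{lemma:Ks}, a single constant $\delta$ works in Corollary~\ref{cor:R} for all the groups $K_{s_n}$ with $n$ large. So for large $n$ the functor $F_n'$, and with it $F_n$, is equivalent to the twist of the inclusion by a bicharacter $\sigma_n$ of $\hat T$.

After a unitary change of basis, the image of $F_n$ is thus the category of $G_{q_n}^{\sigma_n}$. It is contained in $\CC_{Q_n}$, so $Q_n$ is a quantum subgroup of $G_{q_n}^{\sigma_n}$.
\end{proof}

\begin{thebibliography}{BDD11}

\footnotesize\itemsep=0pt

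\bibitem[Art68]{Art68}
M.~Artin, \textit{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem[Ban99]{Ban99}
T.~Banica, \textit{Representations of compact quantum groups and subfactors}, J. Reine Angew. Math. \textbf{509} (1999), 167--198.

\bibitem[BV09]{BV09}
T.~Banica and R.~Vergnioux, \textit{Growth estimates for discrete quantum groups}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{12} (2009), 321--340.

\bibitem[BDD11]{BDD11}
J.~Bhowmick, F.~D'Andrea and L.~D{\k a}browski, \textit{Quantum isometries of the finite noncommutative geometry of the Standard Model}, Commun. Math. Phys. \textbf{307} (2011), 101--131, arXiv:1009.2850.

\bibitem[BG09]{BG09}
J.~Bhowmick and D.~Goswami, \textit{Quantum group of orientation-preserving Riemannian isometries}, J. Funct. Anal. \textbf{257} (2009), 2530--2572.

\bibitem[BM88]{BM88}
E.~Bierstone and P.D.~Milman, \textit{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES \textbf{67} (1988), 5--42.

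\bibitem[BrG02]{BrG02}
K.A.~Brown and K.R.~Goodearl, \textit{Lectures on Algebraic Quantum Groups}, Birkh\"auser, 2002.

\bibitem[Chu74]{Chu74}
B.-Y.~Chu, \textit{Symplectic homogeneous spaces}, Trans. Amer. Math. Soc. \textbf{197} (1974), 145--159.

\bibitem[Con94]{Con94}
A.~Connes, \textit{Noncommutative Geometry}, Academic Press, 1994.

\bibitem[CM08]{CM08}
A.~Connes and M.~Marcolli, \textit{Noncommutative Geometry, Quantum Fields and Motives}, AMS, 2008.

\bibitem[DR89]{DR89}
S.~Doplicher and J.E.~Roberts, \textit{A new duality theory for compact groups}, Invent. Math. \textbf{98} (1989), 157--218.

\bibitem[Dri86]{Dri86}
V.G.~Drinfeld, \textit{Quantum groups}, Proc. ICM Berkeley (1986), 798--820.

\bibitem[Dri90]{Dri90}
V.G.~Drinfeld, \textit{Quasi-Hopf algebras}, Leningrad Math. J. \textbf{1} (1990), 1419--1457.

\bibitem[EK96]{EK96}
P.~Etingof and D.~Kazhdan, \textit{Quantization of Lie bialgebras, I}, Selecta Math. \textbf{2} (1996), 1--41.

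\bibitem[EW17]{EW17}
P.~Etingof and C.~Walton, \textit{Finite dimensional Hopf actions on deformation quantizations}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1917--1925.

\bibitem[Fri67]{Fri67}
J.~Frisch, \textit{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. \textbf{4} (1967), 118--138.

\bibitem[Gos09]{Gos09}
D.~Goswami, \textit{Quantum group of isometries in classical and noncommutative geometry}, Commun. Math. Phys. \textbf{285} (2009), 141--160.

\bibitem[Gos20]{Gos20}
D.~Goswami, \textit{Non-existence of genuine (compact) quantum symmetries of compact, connected smooth manifolds}, Adv. Math. \textbf{369} (2020), 107181.

\bibitem[GJ18]{GJ18}
D.~Goswami and S.~Joardar, \textit{Non-existence of faithful isometric action of compact quantum groups on compact, connected Riemannian manifolds}, Geom. Funct. Anal. \textbf{28} (2018), 146--178.

\bibitem[KW93]{KW93}
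D.~Kazhdan and H.~Wenzl, \textit{Reconstructing monoidal categories}, Adv. Soviet Math. \textbf{16} (1993), 111--136.

\bibitem[LS91]{LS91}
S.~Levendorskii and Y.~Soibelman, \textit{Algebras of functions on compact quantum groups, Schubert cells and quantum tori}, Commun. Math. Phys. \textbf{139} (1991), 141--170.

\bibitem[MZ42]{MZ42}
D.~Montgomery and L.~Zippin, \textit{A theorem on Lie groups}, Bull. Amer. Math. Soc. \textbf{48} (1942), 448--452.

\bibitem[NT13]{NT13}
S.~Neshveyev and L.~Tuset, \textit{Compact Quantum Groups and Their Representation Categories}, Cours Sp\'ecialis\'es \textbf{20}, SMF, 2013.

\bibitem[NY16]{NY16}
S.~Neshveyev and M.~Yamashita, \textit{Classification of non-Kac compact quantum groups of $SU(n)$ type}, Int. Math. Res. Not. (2016), no.~11, 3356--3391, arXiv:1405.6574.

\bibitem[Res90]{Res90}
N.~Reshetikhin, \textit{Multiparameter quantum groups and twisted quasitriangular Hopf algebras}, Lett. Math. Phys. \textbf{20} (1990), 331--335.

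\bibitem[Rie93]{Rie93}
M.A.~Rieffel, \textit{Compact quantum groups associated with toral subgroups}, Contemp. Math. \textbf{145} (1993), 465--491.

\bibitem[Sim80]{Sim80}
B.~Simon, \textit{The classical limit of quantum partition functions}, Commun. Math. Phys. \textbf{71} (1980), 247--276.

\bibitem[TW05]{TW05}
I.~Tuba and H.~Wenzl, \textit{On braided tensor categories of type BCD}, J. Reine Angew. Math. \textbf{581} (2005), 31--69.

\bibitem[Wan98]{Wan98}
S.~Wang, \textit{Quantum symmetry groups of finite spaces}, Commun. Math. Phys. \textbf{195} (1998), 195--211.

\bibitem[Wor88]{Wor88}
S.L.~Woronowicz, \textit{Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups}, Invent. Math. \textbf{93} (1988), 35--76.

\end{thebibliography}
\end{document}
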